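\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title{Free faces and coherence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that a group of type $\FP_2$ is finitely presented if it
  acts properly on a simply connected $2$-complex whose finite
  connected subcomplexes are homotopy equivalent to graphs.  This
  applies to all subgroups of groups with diagrammatically reducible
  presentations and to groups acting properly on CAT(0) $2$-complexes.
  For such groups, the windmill and perimeter hypotheses of McCammond
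  and Wise can be replaced by a homological condition that is
  equivalent to coherence.  We deduce Wise's conjecture that
  nonpositive immersions imply coherence in the case of
  diagrammatically reducible complexes.  In particular, fundamental
  groups of $2$-complexes with nonpositive sectional curvature and
  cycle-free Adian groups are coherent.  We do not prove the conjecture
  in general, but we show that it follows from a conjecture of
  Jaikin-Zapirain about division rings.
\end{abstract}

\maketitle

A group is \emph{coherent} when each of its finitely generated
subgroups has a finite presentation.  McCammond and Wise \cite{MW09}
produced coherent groups by locating extreme $2$-cells in disc diagrams
and then verifying a numerical inequality.  We show that a weak
property of the first kind, the presence of free faces, already reduces
coherence to a homological condition which is necessary as well as
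sufficient (Theorem~\ref{thm:main}).  After the definitions in
\S~\ref{sec:defs}, we review earlier work in \S~\ref{sec:review}.  The
algebraic tools are developed in \S~\ref{sec:closed} and
\S~\ref{sec:frei}, the main theorem is proved in \S~\ref{sec:main}, and
\S~\ref{sec:apps} contains the applications.  Here is a sample, drawn
from Corollaries~\ref{cor:criterion} and~\ref{cor:npi}:

\begin{cor}
  Let $X$ be a diagrammatically reducible $2$-complex, finite or
  infinite.  Then every subgroup of $\pi_1X$ of type $\FP_2(\Q)$ is
  finitely presented.  If $X$ also has nonpositive immersions, then
  $\pi_1X$ is coherent.
\end{cor}

\section{Basic Definitions}\label{sec:defs}

We begin by fixing terminology for complexes, groups and modules.

\begin{defn}[Complexes and actions]
  Complexes and maps are combinatorial, $2$-cells are attached along
  immersed circles, and complexes may be infinite.  An
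  \emph{immersion} is a locally injective map.  Groups act by
  combinatorial automorphisms.  An action is \emph{proper} if every
  cell has finite stabilizer and \emph{cocompact} if there are finitely
  many orbits of cells.
\end{defn}

\begin{defn}[Free faces]
  A $1$-cell is a \emph{free face} if the attaching maps of the
  $2$-cells, taken together, traverse it exactly once.  A
  \emph{collapse} deletes either a free face and its $2$-cell, or a
  vertex of valence one and its edge.  A connected $2$-complex is
  \emph{diagrammatically reducible} if it admits no reduced spherical
  diagram \cite{Ge87}.  Corson and Trace \cite{CT00} showed that this
  holds if and only if every finite subcomplex of the universal cover
  collapses to a graph.  We only use the second description.
\end{defn}

\begin{defn}[Graphlike complexes]
  A $2$-complex $Z$ is \emph{graphlike} if it is simply connected and
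  each of its finite connected subcomplexes is homotopy equivalent to a
  graph.  Note that this forces $H_2(Z)=0$.
\end{defn}

\begin{defn}[Nonpositive immersions]
  A $2$-complex $X$ has \emph{nonpositive immersions} if, for every
  immersion $Y\to X$ with $Y$ compact and connected, either
  $\chi(Y)\le 0$ or $\pi_1Y$ is trivial.
\end{defn}

\begin{defn}[Finiteness properties]
  Let $k$ be $\Z$ or $\Q$.  A group $H$ has \emph{type $\FP_2(k)$} if
  the trivial $kH$-module $k$ has a projective resolution that is
  finitely generated in degrees at most $2$.  Finite presentability
  implies $\FP_2(\Z)$, which implies $\FP_2(\Q)$, which implies finite
  generation.  Bestvina and Brady \cite{BB97} showed that the first
  implication cannot be reversed.  A group is \emph{homologically
  coherent} if all of its finitely generated subgroups have type
  $\FP_2(\Z)$.
\end{defn}

\begin{defn}[Modules]\label{def:modules}
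  Chains and homology have coefficients in $\Q$, and modules are left
  modules.  The augmentation $\Q\Lambda\to\Q$ of a group $\Lambda$ has
  kernel $I_\Lambda$.  For a $\Q\Lambda$-module $M$ and a subgroup
  $C\le\Lambda$, we write $M_C=\Q\otimes_{\Q C}M$ for the coinvariants,
  and a homomorphism $\Theta$ induces a map $\Theta_C$ on them.  For a
  subgroup $N\le\Lambda$ we put
  \[\Delta(\Lambda/N)=\ker\big(\Q[\Lambda/N]\to\Q\big),\qquad
    \delta(g)=gN-N\in\Delta(\Lambda/N).\]
  The assignment $g-1\mapsto\delta(g)$ is a module homomorphism
  $I_\Lambda\to\Delta(\Lambda/N)$.
\end{defn}

The next lemma collects three standard facts.  The first is in
\cite{Br87}, and the third follows from Schanuel's lemma because the
chain modules of a proper action are projective over $\Q H$.

\begin{lem}\label{lem:standard}
  \leavevmode
  \begin{enumerate}
  \item A group acting properly and cocompactly on a simply connected
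    complex is finitely presented.
  \item A retract of a finitely presented group is finitely presented.
  \item If $H$ has type $\FP_2(\Q)$ and acts properly and cocompactly
    on a connected graph $\Gamma$, then $H_1(\Gamma)$ is a finitely
    generated $\Q H$-module.
  \end{enumerate}
\end{lem}

\section{Homological coherence}\label{sec:review}

The main theorem of McCammond and Wise \cite[Theorem~4.14]{MW09} finds
extreme $2$-cells in minimal area disc diagrams over complexes with a
splitting windmill.  When suitable weights exist, their perimeter method
\cite{MW05} then gives coherence, and they apply this to certain
one-relator, staggered and small cancellation groups.  Wise conjectured
that every $2$-complex with nonpositive immersions has a coherent
fundamental group \cite[Conjecture~1.10]{Wi22}.  Jaikin-Zapirain and
Linton proved the homological version.

\begin{thm}[{\cite[Theorem~1.2]{JL25}}]\label{thm:JL}
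  The fundamental group of a $2$-complex with nonpositive immersions is
  homologically coherent.  So is every locally indicable group of
  cohomological dimension two whose second $L^2$-Betti number vanishes.
\end{thm}

The remaining problem is to pass from type $\FP_2$ to a finite
presentation.  We know of three earlier ways to do this.  Gersten
\cite{Ge96} treated subgroups of hyperbolic groups of cohomological
dimension two.  Jaikin-Zapirain and Linton \cite[Theorem~1.3]{JL25}
treated groups acting on trees with coherent vertex stabilizers, and
this gave the coherence of all one-relator and staggered groups.  The
third way uses the Cohen--Lyndon property.  An $\FP_2(\Z)$ group is the
quotient of a finitely presented group by a perfect normal subgroup, and
this property makes the relevant kernel free, hence trivial; see
Jaikin-Zapirain, Linton and S\'anchez-Peralta \cite[\S~5]{JLS}.  For
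the recent characterization of coherence among two-dimensional virtually
RFRS groups, and a discussion of Wise's conjecture, see \cite{FLS}.

Theorem~\ref{thm:main} extends the third method.  It does not subsume
the other two, but it needs neither hyperbolicity nor a splitting.

\begin{defn}[Cohen--Lyndon complexes]
  A simply connected $2$-complex $Z$ is \emph{Cohen--Lyndon} if
  $\pi_1(Z^1)$ has a free basis consisting of one conjugate of the
  boundary loop of each $2$-cell.  A presentation has the Cohen--Lyndon
  property if this holds for its Cayley complex, after $2$-cells with
  the same boundary cycle have been identified.
\end{defn}

\begin{lem}\label{lem:CL}
  Every connected subcomplex $B$ of a Cohen--Lyndon complex $Z$ is
  homotopy equivalent to a graph.
\end{lem}

\begin{proof}
  The group $\pi_1(Z^1)$ is a free product of infinite cyclic groups
  indexed by the $2$-cells.  The boundary loop of a $2$-cell of $B$
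  generates a conjugate of the corresponding factor, and this conjugate
  lies in the subgroup $\pi_1(B^1)$.  By the Kurosh subgroup theorem,
  these loops are conjugate in $\pi_1(B^1)$ to distinct members of a
  free basis.
\end{proof}

Chiswell, Collins and Huebschmann \cite{CCH81} distinguished the
Cohen--Lyndon property from diagrammatic forms of asphericity.  The
following example shows why the argument with free kernels does not
extend to diagrammatically reducible complexes.

\begin{exmp}[Perfect subgroups]\label{ex:perfect}
  Let $y'$ abbreviate $tyt^{-1}$ and consider the presentation
  $\gen{t,b,y\mid b,\ y^{-1}[y',by'b^{-1}]}$ of $\Z$.  The universal
  cover of its $2$-complex is a line with loops $b_k$ and $y_k$ at the
  $k$-th vertex.  There is a $2$-cell on each $b_k$, and a $2$-cell
  $r_k$ expressing $y_k=[y_{k+1},b_ky_{k+1}b_k^{-1}]$.  In a finite
  subcomplex, $y_k$ is a free face for the least $k$ such that $r_k$ is
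  present.  If no $r_k$ is present, then every $2$-cell has a free face.
  So the presentation is diagrammatically reducible.

  Let $A$ be the union of the $1$-skeleton and all the $r_k$.  The normal
  closure of the $y_k$ in $\pi_1A$ is perfect.  It is also nontrivial.
  Indeed, imposing the relations $r_k$ for $-m\le k<m$ leaves a free
  group in which $y_m$ and the $b_k$ belong to a basis, and
  $y_{m-1},y_{m-2},\dots,y_{-m}$ are successively seen to be nontrivial
  in it.  Thus $\pi_1A$ is not free, and the Cohen--Lyndon property
  fails.
\end{exmp}

Our proof runs as follows.  Let $H$ act properly on $Z$, and let
$\Gamma\subset Z$ be a connected cocompact invariant graph.  Type
$\FP_2$ gives a cocompact subcomplex $A$ in which the loops of $\Gamma$
bound chains, and we need them to bound discs.  The $2$-cells missing
from $A$ kill these loops, and they are homologically independent
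relative to $\Gamma$.  This resembles Howie's theorem \cite{Ho81} that
independent systems of equations over a locally indicable group are
solvable.  His theorem does not apply, because $(A,\Gamma)$ has relative
$2$-cycles.  In \S~\ref{sec:main} we split these cycles off by an
idempotent, and in \S~\ref{sec:frei} we prove a version of Howie's
theorem that needs only this algebraic splitting.

The arguments in \S~\ref{sec:closed} are modelled on Howie's towers.
Modules such as $\Delta(\Lambda/N)$ are central in \cite{JLS}.
Separating finitely many generators of a relation module from an
independent system of remaining relators is also a step in the recent
counterexample to the Eilenberg--Ganea conjecture \cite{OAI}, which
continues with a degree argument in $\mathrm{SU}(2)$.

\section{Closed subgroups}\label{sec:closed}

In this section $\Lambda$ is an arbitrary group.  We introduce the
subgroups that will take the place of the stages of a tower.

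\begin{defn}[Closed subgroups]
  Given subgroups $U\le V$, we say that $U$ \emph{spans} $V$ if
  $H_1(U)\to H_1(V)$ is onto.  Equivalently, the only homomorphism
  $V\to\Q$ that vanishes on $U$ is zero.  A subgroup $C\le\Lambda$ is
  \emph{closed} if every finite set $E\subset\Lambda$ for which $C$
  spans $\gen{C,E}$ is contained in $C$.  For $U\le\Lambda$, let
  $\mathcal D(U)$ be the set of subgroups $\gen{U,E}$, with $E$ finite,
  that are spanned by $U$.  Their union $\overline U$ is the
  \emph{closure} of $U$.
\end{defn}

The group $\Lambda$ is closed in itself.  We will often use the fact
that a linear relation which holds in $H_1$ of a directed union already
holds in $H_1$ of one of its members.

\begin{lem}[Closures]\label{lem:closure}
  Let $U$ and $C$ be subgroups of $\Lambda$, with $C$ closed.
  \begin{enumerate}
  \item The set $\mathcal D(U)$ is directed, $U$ spans $\overline U$,
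    and $\overline U$ is the smallest closed subgroup containing $U$.
  \item The kernel of every homomorphism $\phi:C\to\Q$ is closed.
  \item If $g\notin C$ and $T$ is the closure of $\gen{C,g}$, then there
    is a homomorphism $\phi:T\to\Q$ with $\phi(C)=0$ and $\phi(g)=1$.
  \end{enumerate}
\end{lem}

\begin{proof}
  (1) If $U$ spans two subgroups, then it spans the subgroup they
  generate.  So $\mathcal D(U)$ is directed and $U$ spans
  $\overline U$.  Suppose that $\overline U$ spans
  $\gen{\overline U,E}$ with $E$ finite.  The class of each element of
  $E$ is then a combination of classes from $U$, and these finitely many
  relations hold in $H_1(\gen{V,E})$ for some $V\in\mathcal D(U)$.  Hence
  $\gen{V,E}\in\mathcal D(U)$ and $E\subset\overline U$, so
  $\overline U$ is closed.  If $U\le C$ and
  $\gen{U,E}\in\mathcal D(U)$, then $C$ spans $\gen{C,E}$ and so
  $E\subset C$.  Thus $\overline U\le C$.

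  (2) Suppose that $K=\ker\phi$ spans $\gen{K,E}$.  Then $C$ spans
  $\gen{C,E}$, so $E\subset C$.  Now $\phi$ is defined on $\gen{K,E}$
  and vanishes on $K$, so it vanishes on $E$.

  (3) Otherwise the class of $g$ in $H_1(T)$ is a combination of classes
  from $C$.  The same is then true in $H_1(V)$ for some
  $V\in\mathcal D(\gen{C,g})$.  Hence $C$ spans $V$, which gives
  $g\in C$.
\end{proof}

When $\Lambda$ is locally indicable the trivial subgroup is closed, and
in that case the next lemma is due to Howie and Schneebeli \cite{HS83}.

\begin{lem}[Independence]\label{lem:indep}
  Let $\Theta:P\to P'$ be a homomorphism of free $\Q\Lambda$-modules.
  If $\Theta_\Lambda$ is injective, then $\Theta_C$ is injective for
  every closed subgroup $C$.
\end{lem}

\begin{proof}
  Fix a basis of $P$.  Then $P_C$ is a direct sum of copies of
  $\Q[C\backslash\Lambda]$, and the \emph{support} of $x\in P_C$ is the
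  finite set of cosets occurring in some coordinate of $x$.  Suppose the
  lemma fails.  Choose a closed subgroup $C$ and a nonzero
  $x\in\ker\Theta_C$ whose support $\{Cg_1,\dots,Cg_m\}$ has the least
  possible size.  If $m=1$, then $x$ has nonzero image in
  $\ker\Theta_\Lambda$.  So $m\ge2$.

  For a subgroup $T\ge C$, let $\pi(T)$ be the set of pairs $(i,j)$ with
  $i\ne j$ and $Tg_i=Tg_j$.  For $i\neq j$, let $T_{ij}$ be the closure
  of $\gen{C,g_ig_j^{-1}}$.  Choose $T=T_{ij}$ with $\pi(T)$ as small as
  possible.  By Lemma~\ref{lem:closure}, there is $\phi:T\to\Q$ with
  $\phi(C)=0$ and $\phi(g_ig_j^{-1})=1$, and $K=\ker\phi$ is closed.  If
  $(k,l)\in\pi(K)$, then $T_{kl}\le K$, and so
  $\pi(T_{kl})\subset\pi(K)\subsetneq\pi(T)$, contrary to the choice of
  $T$.  Thus the cosets $Kg_1,\dots,Kg_m$ are distinct, and the image
  $y$ of $x$ in $P_K$ is a nonzero element of $\ker\Theta_K$.

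  The group $T/K$ embeds in $\Q$, so it is locally cyclic and
  $\Q[T/K]$ is a domain.  The modules $P_K$ and $P'_K$ are free over
  $\Q[T/K]$, and $\Theta_K$ is linear over this ring.  A basis of $P_K$
  is obtained by choosing one $K$-coset in each $T$-coset, in each
  coordinate.  The finitely many nonzero coefficients of $y$ in this
  basis lie in $\Q[t^{\pm1}]$ for some $t\in T/K$ with $t\neq1$.  Write
  $y=(t-1)^ry'$, where the coefficients of $y'$ are Laurent polynomials
  that do not all vanish at $t=1$.  Then $\Theta_K(y')=0$, and the image
  of $y'$ in $P_T$ is a nonzero element of $\ker\Theta_T$.  Its support
  lies in $\{Tg_1,\dots,Tg_m\}$, which has fewer than $m$ elements.
  Since $T$ is closed, this contradicts the choice of $x$.
\end{proof}

We also need the analogue of a maximal tower lift.

\begin{lem}[Separating conjugates]\label{lem:top}
  Let $a_i=g_ic_ig_i^{-1}$ for $1\le i\le m$, where
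  $g_i,c_i\in\Lambda$.  There are a closed subgroup $C$, a finitely
  generated subgroup $S\le C$ containing every $a_i$, and a subset
  $J\subset\{1,\dots,m\}$ such that
  \begin{enumerate}
  \item the classes of the $a_j$ with $j\in J$ span $H_1(S)$, and
  \item the pairs $(Cg_j,c_j)$ with $j\in J$ are distinct.
  \end{enumerate}
\end{lem}

\begin{proof}
  Each closed subgroup $C$ containing the $a_i$ defines an equivalence
  relation, in which $i\sim j$ when $c_i=c_j$ and $Cg_i=Cg_j$.  Choose
  $C$ so that the number of classes is as large as possible.  Let $U$ be
  generated by the $a_i$ and by the elements $g_ig_j^{-1}$ with
  $i\sim j$.  Since $U\le\overline U\le C$, the subgroup $\overline U$
  defines the same relation, and we may assume that $C=\overline U$.

  We claim that the $a_i$ span $H_1(C)$.  If not, there is a nonzero
  $\phi:C\to\Q$ vanishing on every $a_i$.  Since $U$ spans $C$, we have
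  $\phi(g_ig_j^{-1})\ne0$ for some $i\sim j$.  Then $\ker\phi$ is a
  closed subgroup that contains the $a_i$ and defines a strictly finer
  relation, which is impossible.

  So each of the finitely many generators of $U$ is a combination of the
  $a_i$ in $H_1(C)$, and hence in $H_1(S)$ for some
  $S\in\mathcal D(U)$.  The group $S$ is finitely generated and the
  $a_i$ span $H_1(S)$.  When $i\sim j$, the element $g_ig_j^{-1}\in S$
  conjugates $a_j$ to $a_i$.  We can therefore let $J$ consist of one
  index from each class.
\end{proof}

\section{A Freiheitssatz}\label{sec:frei}

In this section we give conditions under which a subgroup meets a normal
closure trivially.  The hypothesis on the ambient group is phrased in the
language of Cohn localization.

\begin{defn}[Localizable groups]
  A group $\Lambda$ is \emph{localizable} if there is a ring
  homomorphism $\Q\Lambda\to R$ that is injective on $\Lambda$, and under
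  which every square matrix with invertible augmentation becomes
  invertible.
\end{defn}

\begin{lem}\label{lem:localizable}
  Finitely generated free groups are localizable, and a direct limit of
  localizable groups is localizable.
\end{lem}

\begin{proof}
  For a free group, use the Magnus embedding $x_i\mapsto1+X_i$ into the
  ring of noncommutative power series over $\Q$.  The augmentation
  becomes the constant term, and a matrix of power series with
  invertible constant term is invertible.

  Now let $\Lambda=\varinjlim\Lambda_i$, with homomorphisms
  $\Q\Lambda_i\to R_i$ as in the definition.  Let $R$ be the quotient of
  $\prod R_i$ in which two families are identified if they eventually
  agree.  Each element of $\Q\Lambda$ has compatible representatives in
  $\Q\Lambda_i$ for all large $i$, and this defines $\Q\Lambda\to R$.
  The representatives of a nontrivial element of $\Lambda$ are
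  nontrivial, and those of a matrix have the same augmentation as the
  matrix.  Both required properties follow.
\end{proof}

\begin{thm}[Freiheitssatz]\label{thm:frei}
  Let $\Lambda$ be localizable, let $N\le\Lambda$, and put
  $\Delta=\Delta(\Lambda/N)$.  Suppose there is an exact sequence
  \[P_2\xrightarrow{\ \partial\ }P_1\longrightarrow\Delta
    \longrightarrow0\]
  in which $P_1$ and $P_2$ are projective $\Q\Lambda$-modules and
  $\partial_\Lambda$ is injective.  Let $\mathcal C$ be a subset of
  $\Lambda$ such that the elements $\delta(c)$, $c\in\mathcal C$, are
  linearly independent in $\Delta_\Lambda$.  Then $N$ intersects the
  normal closure of $\mathcal C$ trivially.
\end{thm}

\begin{proof}
  Adding the identity map of a large free module to $\partial$, we may
  assume by the Eilenberg swindle that $P_1$ and $P_2$ are free.  Let
  $\gamma\in N$ be a word in conjugates $a_i=g_ic_ig_i^{-1}$ of elements
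  $c_i\in\mathcal C$.  Take $C$, $S$ and $J$ from Lemma~\ref{lem:top},
  and renumber so that $J=\{1,\dots,n\}$.  Note that $\gamma\in S$.  Fix
  $\Q\Lambda\to R$ as in the definition of a localizable group.

  We first show that $\delta(a_1),\dots,\delta(a_n)$ are independent in
  $\Delta_C$.  Let $F$ be the free $\Q\Lambda$-module on $\mathcal C$.
  Extend $\partial$ to $\Theta:P_2\oplus F\to P_1$ by sending each
  $c\in\mathcal C$ to a lift of $\delta(c)$.  Our hypotheses say that
  $\Theta_\Lambda$ is injective, so $\Theta_C$ is injective by
  Lemma~\ref{lem:indep}.  Therefore $\partial_C$ is injective, and the
  elements $g\delta(c)$ corresponding to distinct pairs $(Cg,c)$ are
  independent in its cokernel $\Delta_C$.  A direct calculation gives
  \[\delta(a_i)=g_i\delta(c_i)+(1-a_i)\delta(g_i).\]
  The last term vanishes in $\Delta_C$ because $a_i\in C$.  The claim now
  follows from Lemma~\ref{lem:top}(2).

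  Next we show that $1\otimes\delta(a_1),\dots,1\otimes\delta(a_n)$ are
  $R$-linearly independent in $R\otimes_{\Q C}\Delta$.  Extend
  $\partial$ to a map $\Psi:P_2\oplus(\Q C)^n\to P_1$ of free
  $\Q C$-modules by sending the $i$-th new basis element to a lift of
  $\delta(a_i)$.  We have just shown that $\Psi_C$ is injective.  So any
  $r$ rows of the matrix of $\Psi$ contain an $r\times r$ submatrix with
  invertible augmentation, and this submatrix is invertible over $R$.
  Hence $R\otimes_{\Q C}\Psi$ is injective, and the claim follows by
  right exactness of the tensor product.

  Finally, let $s_1,\dots,s_k$ generate $S$.  Let $\sigma$ and $\alpha$
  be the columns with entries $s_j-1$ and $a_i-1$, where $1\le j\le k$
  and $1\le i\le n$.  The entries of $\sigma$ generate the module $I_S$,
  and those of $\alpha$ span $I_S/I_S^2\cong H_1(S)$.  Thus there are a
  rational matrix $\lambda$, a square matrix $\mu$ with entries in
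  $I_S$, and a row $q$ over $\Q S$ such that
  \begin{equation}\label{eq:relations}
    (1-\mu)\sigma=\lambda\alpha
    \qquad\text{and}\qquad \gamma-1=q\sigma .
  \end{equation}
  The matrix $1-\mu$ is invertible over $R$.  Put
  $\rho=q(1-\mu)^{-1}\lambda\in R^n$.  By \eqref{eq:relations}, every
  $\Q S$-linear map $f$ from $I_S$ to an $R$-module satisfies
  \[f(\gamma-1)=\sum_{i=1}^n\rho_i\,f(a_i-1).\]
  Take $f(s-1)=1\otimes\delta(s)\in R\otimes_{\Q C}\Delta$.  The left
  side is zero because $\gamma\in N$, so $\rho=0$.  Now take $f$ to be
  the natural map $I_S\to R$.  We find that $\gamma-1=0$ in $R$, and
  hence $\gamma=1$.
\end{proof}

\section{Finite presentations}\label{sec:main}

In this section we prove the main theorem (Theorem~\ref{thm:main}).
Throughout, $H$ acts properly on a simply connected $2$-complex $Z$ with
$H_2(Z)=0$.  Until the final theorem, $\Gamma\subset Z^1$ is a fixed
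connected, invariant, cocompact subgraph with a base vertex $v$.

\begin{defn}[Lifted actions]
  A \emph{stage} is a connected invariant subcomplex $A$ with
  $\Gamma\subset A\subset Z$.  Let $L_A$ be the group of pairs $(h,p)$,
  where $h\in H$ and $p$ is a homotopy class of paths in $A$ from $v$ to
  $hv$, with product $(h,p)(h',p')=(hh',p\cdot hp')$.  There is an exact
  sequence
  \[1\to\pi_1(A,v)\to L_A\to H\to1 .\]
  The group $L_A$ acts on the universal cover $\widetilde A$ by lifts of
  the elements of $H$, and the stabilizer of a cell maps isomorphically
  onto the stabilizer of its image in $A$.  An inclusion of stages
  $A\subset A'$ induces $L_A\to L_{A'}$ and an equivariant map
  $\widetilde A\to\widetilde{A'}$.  The cocompact stages form a directed
  set with union $Z$.  Since $Z$ is simply connected, the direct limit of
  the corresponding groups $L_A$ is $L_Z=H$.
\end{defn}

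\begin{defn}[Relative chains]
  Let $\Gamma^A$ be the preimage of $\Gamma$ in $\widetilde A$, and put
  $D^A_*=C_*(\widetilde A,\Gamma^A)$.  Each orbit of cells outside
  $\Gamma^A$ contributes a summand induced from a one-dimensional
  representation of a finite group.  So the $D^A_i$ are projective
  $\Q L_A$-modules.  If $A\subset A'$, then
  $\Q L_{A'}\otimes_{\Q L_A}D_*^A$ is the subcomplex of $D_*^{A'}$
  spanned by the cells lying over $A$.  In particular, the
  $\pi_1A$-coinvariants of $D^A_*$ are $C_*(A,\Gamma)$.
\end{defn}

We regard $K=H_2(Z,\Gamma)$ as a submodule of $C_2(Z)$.  Since
$H_2(Z)=H_1(Z)=0$, it is isomorphic to $H_1(\Gamma)$.

\begin{lem}[Splitting off cycles]\label{lem:split}
  Suppose that $H_1(\Gamma)$ is a finitely generated $\Q H$-module.  Then
  there is a cocompact stage $A$ with $K\subset C_2(A)$ and with the
  following property.  For every stage $A'\supset A$, there is an
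  idempotent endomorphism $e$ of $D_2^{A'}$ such that $\partial e=0$ and
  such that the induced endomorphism of $C_2(A')$ has image $K$.
\end{lem}

\begin{proof}
  The sequence $0\to K\to D^Z_2\to D^Z_1\to D^Z_0\to0$ is exact and the
  $D^Z_i$ are projective, so there is a $\Q H$-linear retraction
  $D_2^Z\to K$.  Since $K$ is finitely generated, it lies in $C_2(A_0)$
  for some cocompact stage $A_0$.  The retraction restricts to an
  idempotent endomorphism $\bar e$ of $C_2(A_0)$ with image $K$, and
  $\partial\bar e=0$.

  For a stage $A\supset A_0$, let
  $E^A_i=\Q L_A\otimes_{\Q L_{A_0}}D_i^{A_0}$, so that
  $E^Z_2=C_2(A_0)$.  The module $D_2^{A_0}$ is finitely generated and
  projective, so taking homomorphisms out of it commutes with direct
  limits.  As $\Q H=\varinjlim\Q L_A$, it follows that
  \[\operatorname{Hom}_{\Q H}(E^Z_2,E^Z_i)
    =\varinjlim\operatorname{Hom}_{\Q L_A}(E^A_2,E^A_i),\]
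  where the limit is over cocompact stages.  Therefore $\bar e$ is
  induced by an endomorphism $e$ of $E_2^A$ for some cocompact stage $A$.
  The maps $e^2-e$ and $\partial e$ vanish in the limit, so they vanish
  after enlarging $A$.  For $A'\supset A$, extend scalars to obtain an
  endomorphism of $E_2^{A'}$, and define it to be zero on the $2$-cells
  that do not lie over $A_0$.
\end{proof}

We can now turn homological fillings into discs.

\begin{thm}[Cocompact fillings]\label{thm:fill}
  Suppose that every finite connected subcomplex of $Z$ has a localizable
  fundamental group, and that $H_1(\Gamma)$ is a finitely generated
  $\Q H$-module.  Then there is a cocompact stage $A$ in which every loop
  of $\Gamma$ is null-homotopic.
\end{thm}

\begin{proof}
  Take $A$ from Lemma~\ref{lem:split}, and let $A'=A\cup Z^1$.  Put
  $\Lambda=\pi_1(A',v)$, and let $N\le\Lambda$ be the image of
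  $\pi_1(\Gamma,v)$.  The map $\pi_1A\to\Lambda$ is injective, because
  only vertices and edges have been added.  It therefore suffices to show
  that $N$ is trivial, and we do this with Theorem~\ref{thm:frei}.  The
  group $\Lambda$ is the direct limit of the fundamental groups of the
  finite connected subcomplexes of $A'$ containing $v$, so it is
  localizable by Lemma~\ref{lem:localizable}.

  Write $D_i=D_i^{A'}$, let $e$ be the idempotent from
  Lemma~\ref{lem:split}, and put
  \[P_2=\ker(e:D_2\to D_2),\qquad P_1=\ker(\partial:D_1\to D_0).\]
  The map $D_1\to D_0$ is onto and hence splits.  Thus $P_1$ and $P_2$
  are direct summands of $D_1$ and $D_2$, and they are projective over
  $\Q\Lambda$.  Since $\partial e=0$, we have
  $\partial P_2=\partial D_2$.  The cokernel of $\partial:P_2\to P_1$ is
  therefore
  \[H_1(\widetilde{A'},\Gamma^{A'})\cong\widetilde H_0(\Gamma^{A'})
    \cong\Delta(\Lambda/N).\]
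  Here the first isomorphism holds because $\widetilde{A'}$ is simply
  connected, and the second because the set of components of
  $\Gamma^{A'}$ is $\Lambda/N$.  The element $\delta(g)$ corresponds to
  the lift of the loop $g$ at the base vertex.

  Now take $\Lambda$-coinvariants.  The module $(P_1)_\Lambda$ consists
  of the relative $1$-cycles of $(A',\Gamma)$, and $(P_2)_\Lambda$ is a
  complement to $K$ in $C_2(A')$.  The relative $2$-cycles of
  $(A',\Gamma)$ are exactly the elements of $K$, so
  $(P_2)_\Lambda\to(P_1)_\Lambda$ is injective.  Its cokernel
  $\Delta(\Lambda/N)_\Lambda$ is $H_1(A',\Gamma)$, and $\delta(g)$ maps
  to the class of the loop $g$.

  For each $2$-cell $\tau$ of $Z$ outside $A'$, choose
  $c_\tau\in\Lambda$ freely homotopic to its boundary loop.  A linear
  relation among the $c_\tau$ in $H_1(A',\Gamma)$ gives a relative
  $2$-cycle of $(Z,\Gamma)$ having the same coefficients on the cells
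  $\tau$.  This cycle lies in $K\subset C_2(A)$, so the coefficients are
  zero.  Thus the $\delta(c_\tau)$ are independent, and
  Theorem~\ref{thm:frei} shows that $N$ meets the normal closure of the
  $c_\tau$ trivially.  That normal closure is all of $\Lambda$, since $Z$
  is simply connected.
\end{proof}

\begin{thm}[Finite presentations]\label{thm:main}
  Let $H$ act properly on a simply connected $2$-complex $Z$.  Suppose
  that $Z$ is graphlike or, more generally, that $H_2(Z)=0$ and every
  finite connected subcomplex of $Z$ has a localizable fundamental group.
  Then $H$ is finitely presented if and only if it has type $\FP_2(\Q)$.
\end{thm}

\begin{proof}
  The first hypothesis implies the second by
  Lemma~\ref{lem:localizable}.  Suppose $H$ has type $\FP_2(\Q)$.  Join a
  vertex $v$ by edge paths to its images under a finite generating set,
  and let $\Gamma$ be the union of all translates of $v$ and of these
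  paths.  Then $\Gamma$ is connected, invariant and cocompact, and
  $H_1(\Gamma)$ is finitely generated by Lemma~\ref{lem:standard}(3).
  Take $A$ from Theorem~\ref{thm:fill}.  The homomorphism
  $L_\Gamma\to L_A$ kills $\pi_1\Gamma$, so it induces a section
  $H\to L_A$ of the projection $L_A\to H$.  Thus $H$ is a retract of
  $L_A$, which acts properly and cocompactly on $\widetilde A$.  Parts
  (1) and (2) of Lemma~\ref{lem:standard} complete the proof.
\end{proof}

\section{Applications to coherence}\label{sec:apps}

A proper action restricts to a proper action of every subgroup, so
Theorem~\ref{thm:main} is a criterion for coherence.  We first identify
complexes to which it applies, and then combine it with
Theorem~\ref{thm:JL}.

\subsection{Graphlike complexes}

We start with the complexes of McCammond and Wise.  A splitting windmill
\cite[Definitions~3.2 and~3.7]{MW09} in a complex without redundant
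$2$-cells or proper powers satisfies the hypothesis of the next lemma.

\begin{lem}[Windmills]\label{lem:windmill}
  Suppose that a connected $2$-complex $X$ can be subdivided into
  subcomplexes $Y$ and $Y'$ that meet in a graph $\Sigma$.  Assume that
  $\Sigma$ meets the original $1$-skeleton in isolated points, and that
  it cuts each original $2$-cell along a nonempty finite family of
  disjoint arcs, each having $Y$ on one side and $Y'$ on the other.  If
  every component of $\Sigma$ is $\pi_1$-injective in $X$, then
  $\widetilde X$ is graphlike.
\end{lem}

\begin{proof}
  Let $B\subset\widetilde X$ be a finite connected subcomplex, and let
  $Y_B$, $Y'_B$ and $\Sigma_B$ be the preimages in $B$.  Then $\Sigma_B$
  is a forest.  The arcs cut the $2$-cells of $B$ into discs, and each
  disc in $Y_B$ has an arc on its boundary that borders no other disc in
  $Y_B$.  So $Y_B$ collapses to a graph, and the same holds for $Y'_B$.
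  Their union along a forest is homotopy equivalent to a graph.
\end{proof}

\begin{cor}[Coherence criterion]\label{cor:criterion}
  Let $G$ be one of the following:
  \begin{enumerate}
  \item the fundamental group of a diagrammatically reducible
    $2$-complex;
  \item a group acting properly on a piecewise Euclidean CAT(0)
    $2$-complex;
  \item a group with a Cohen--Lyndon presentation;
  \item the fundamental group of a complex as in
    Lemma~\ref{lem:windmill}.
  \end{enumerate}
  Then every subgroup of $G$ of type $\FP_2(\Q)$ is finitely presented.
  In particular, $G$ is coherent if and only if it is homologically
  coherent.
\end{cor}

\begin{proof}
  In each case $G$ acts properly on a graphlike complex.  In (1) this is
  the universal cover, and (2) is similar because CAT(0) $2$-complexes
  are diagrammatically reducible \cite{Ge87}.  For (3) and (4), use
  Lemmas~\ref{lem:CL} and~\ref{lem:windmill}.
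\end{proof}

Case (3) includes one-relator and staggered presentations
\cite{CL63,CCH81} and $C(6)$ and $C(4)$--$T(4)$ presentations
\cite{AD}.  These are the three settings of the applications in
\cite{MW09}.  Cases (3) and (4) can also be reached by the methods
recalled in \S~\ref{sec:review}.  To our knowledge, cases (1) and (2)
are new.  Read contrapositively, they restrict the geometry of groups
such as those in \cite{BB97,Le18}.

\begin{cor}
  A group of type $\FP_2(\Q)$ that is not finitely presented has no
  diagrammatically reducible presentation, even an infinite one, and it
  does not act properly on a piecewise Euclidean CAT(0) $2$-complex.
\end{cor}

\begin{rem}[Stabilizers]
  In contrast with the theorem for trees, finite stabilizers cannot be
  replaced by coherent ones in Theorem~\ref{thm:main}.  Barycentrically
  subdivide a finite acyclic simplicial $2$-complex that is not simply
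  connected.  Its vertices fall into three sets $V_1,V_2,V_3$, none
  containing both ends of an edge.  For $i=1,2$, the associated
  right-angled Artin group is an HNN extension with stable letters $V_i$,
  so it acts on a tree $T_i$.  The retraction killing $V_1$ embeds each
  vertex stabilizer of $T_1\times T_2$ in a conjugate of the free group
  $\gen{V_3}$.  Thus the Bestvina--Brady subgroup acts on a CAT(0)
  $2$-complex with free vertex stabilizers.  It has type $\FP_2(\Z)$ and
  is not finitely presented \cite{BB97}.
\end{rem}

\subsection{Nonpositive immersions}

Theorems~\ref{thm:JL} and~\ref{thm:main} immediately give the following.

\begin{cor}\label{cor:npi}
  Let $X$ be a connected $2$-complex whose universal cover is graphlike,
  for example a diagrammatically reducible complex.  Suppose that $X$ has
  nonpositive immersions, or that $\pi_1X$ is locally indicable with
  vanishing second $L^2$-Betti number.  Then $\pi_1X$ is coherent.
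\end{cor}

For the collapsing form of nonpositive immersions, no further hypothesis
is needed.

\begin{cor}[Collapsing immersions]\label{cor:collapsing}
  Let $X$ be a connected $2$-complex.  Suppose that every compact
  connected complex $Y$ immersed in $X$ either has $\chi(Y)\le0$ or
  collapses to a point.  Then $\pi_1X$ is coherent.
\end{cor}

\begin{proof}
  The complex $X$ has nonpositive immersions, so we only need to check
  that $\widetilde X$ is graphlike.  Let $B\subset\widetilde X$ be finite
  and connected.  Attaching finitely many disc diagrams to $B$ gives a
  compact simply connected complex $B^+$ and a map $B^+\to\widetilde X$
  extending the inclusion.  Repeatedly replace the target by the
  universal cover of the image, and lift the map.  The number of cells in
  the image increases until the image is simply connected, so this tower
  terminates \cite{Ho81}.  The final image $Y$ is compact, simply
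  connected, and immersed in $X$.  Since $\chi(Y)\ge1$, it collapses to a
  point.  Now $B$ embeds in $Y$, and in any subcomplex of $Y$ the first
  $2$-cell to be collapsed has a free face.  Hence $B$ collapses to a
  graph.
\end{proof}

\begin{defn}[Sectional curvature]
  Assign a real angle to each corner of each $2$-cell of $X$, so that the
  edges of the vertex links carry angles.  The curvature of an $n$-sided
  $2$-cell is its angle sum minus $(n-2)\pi$.  The curvature of a finite
  subgraph $\Sigma$ of a link is
  \[\kappa(\Sigma)=2\pi-\pi\chi(\Sigma)
    -\sum_{\text{edges of }\Sigma}\text{angle}.\]
  Following Wise \cite{Wi04}, $X$ has \emph{nonpositive sectional
  curvature} if all $2$-cells have curvature at most $0$, and
  $\kappa(\Sigma)\le0$ whenever $\Sigma$ is connected, has an edge, and
  has no vertex of valence one.
\end{defn}

Wise \cite{Wi04} proved coherence for compact complexes of negative
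sectional curvature.  His Gauss--Bonnet calculation now gives the
nonpositive case as well.

\begin{cor}\label{cor:sectional}
  The fundamental group of a connected $2$-complex with nonpositive
  sectional curvature is coherent.
\end{cor}

\begin{proof}
  Let $Y$ be compact, connected and immersed in the complex, and give it
  the induced angles.  After collapsing as far as possible, suppose that
  $Y$ is not a point.  Then each link is nonempty, is not a single point,
  and has no vertex of valence one.  A connected link therefore has
  $\kappa\le0$.  If a link has $c\ge2$ components, then each component
  has $\kappa\le\pi$, and so the link has
  $\kappa\le c\pi-2\pi(c-1)\le0$.  The curvatures of the links and
  $2$-cells of $Y$ add up to $2\pi\chi(Y)$.  Thus $\chi(Y)\le0$, and
  Corollary~\ref{cor:collapsing} applies.
\end{proof}

Here is an application that can be checked directly from a presentation.
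An \emph{Adian presentation} has relations $u_i=v_i$, where $u_i$ and
$v_i$ are nonempty positive words.  Its \emph{left graph} has the
generators as vertices and, for each $i$, an edge joining the first
letters of $u_i$ and $v_i$.  The \emph{right graph} is defined in the
same way using last letters.  The presentation is \emph{cycle-free} if
both graphs are forests.

\begin{cor}
  Every group with a cycle-free Adian presentation is coherent.
\end{cor}

\begin{proof}
  We use a well-known angle assignment; compare \cite{Ge87,Wi04}.  In
  each $2$-cell, give angle $0$ to the two corners where $u_i$ and $v_i$
  meet and angle $\pi$ to the others.  The $2$-cells then have curvature
  $0$.  In the link, the edges of angle $0$ form a copy of the left graph
  on the outgoing ends and a copy of the right graph on the incoming
  ends.  Each edge of angle $\pi$ joins an incoming end to an outgoing
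  end.

  Let $\Sigma$ be a finite connected subgraph with an edge and with no
  vertex of valence one.  Deleting its edges of angle $\pi$ leaves a
  forest, with $c$ components say, and $\kappa(\Sigma)=(2-c)\pi$.  Since
  $\Sigma$ is not a tree, it has an edge of angle $\pi$.  It therefore
  contains both incoming and outgoing ends, and $c\ge2$.  Now apply
  Corollary~\ref{cor:sectional}.
\end{proof}

\subsection{The general conjecture}

A complex with nonpositive immersions need not have a graphlike universal
cover, and we have not proved Wise's conjecture for all such complexes.
The second form of Theorem~\ref{thm:main} isolates what is missing.

\begin{cor}\label{cor:conditional}
  Let $X$ be a connected $2$-complex with nonpositive immersions.  If
  every finite connected subcomplex of $\widetilde X$ has a localizable
  fundamental group, then $\pi_1X$ is coherent.  In particular, if every
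  finitely generated locally indicable group is localizable, then Wise's
  conjecture holds.
\end{cor}

\begin{proof}
  We may assume that $\pi_1X\ne1$, in which case $X$ is aspherical
  \cite[\S~2]{JL25} and $H_2(\widetilde X)=0$.  The first assertion then
  follows from Theorems~\ref{thm:JL} and~\ref{thm:main}.  Finite
  connected subcomplexes of $\widetilde X$ have nonpositive immersions,
  so their fundamental groups are locally indicable
  \cite[Theorem~3.3]{Wi22}.  This gives the second assertion.
\end{proof}

Jaikin-Zapirain \cite{Ja21} conjectured that the group algebra of a
locally indicable group $\Lambda$ embeds in a Hughes-free division ring
which is \emph{universal}.  Universality means that the rank of a matrix
over this division ring is at least its rank under any other homomorphism
from $\Q\Lambda$ to a division ring.  Applied to the augmentation, it
shows that $\Lambda$ is localizable.  Thus his conjecture implies Wise's.
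He proved it for groups that are residually (locally indicable and
amenable), so Corollary~\ref{cor:conditional} applies unconditionally
when the finite connected subcomplexes of $\widetilde X$ have fundamental
groups of this kind.

\end{document}
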